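# Generalized Monge–Ampère and deformed Hermitian–Yang–Mills equations without stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Calabi–Yau type theorem for the general inverse $\sigma_k$ equations defined by strictly right-Noetherian polynomials, with no stability or semistability hypothesis. Weak solutions exist and are unique for $L^1$ densities. For smooth nondegenerate data they are smooth outside a proper analytic set. As applications, we solve the generalized Monge–Ampère equation at its minimal slope in every big class and the supercritical deformed Hermitian–Yang–Mills equation at its minimal phase. We also prove that the mixed Hessian flow converges in every Kähler class.

## 1. Introduction

Let $X$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $\omega$ be a smooth closed semipositive $(1,1)$-form that is positive definite almost everywhere, and put $\beta=[\omega]$. Fix $\alpha\in H^{1,1}(X,\mathbb R)$ and a smooth form $\theta\in\alpha$.

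A *current in $\alpha$* is $T=\theta_u:=\theta+dd^cu$, where $u$ is quasi-psh and $dd^c=i\partial\bar\partial$. Its absolutely continuous part is denoted $T_{ac}$. For a polynomial $r(x)=\sum r_kx^k$ of degree $d\le n$, write
$$\langle r(T)\rangle=\sum r_k\langle T^k\rangle\wedge\omega^{d-k}.$$
The brackets denote the non-pluripolar product [BEGZ], extended by multilinearity.

### 1.1. Known results

The generalized Monge–Ampère (gMA) equation, with its cone condition, is
$$\langle P(T)\rangle=c_0\omega^n,\qquad \langle P^{(j)}(T)\rangle\ge0\quad(1\le j<n),\tag{1.1}$$
where $P(x)=x^n-\sum_{k=1}^{n-1}c_kx^k$ and $c_1,\dots,c_{n-1}\ge0$. Smooth solvability is governed by strict inequalities between intersection numbers [DP, FM1]. The following is known when these fail.

* Murakami [M] proved existence and uniqueness for (1.1) in the *boundary case*. This means that the strict inequalities hold for Kähler classes $\alpha_i\to\alpha$, Kähler forms $\omega_i\searrow\omega$ and constants $c_{k,i}\searrow c_k$. He assumes that $c_0$ is continuous and $c_0>-\varepsilon$. He proved an analogue for the supercritical deformed Hermitian–Yang–Mills (dHYM) equation and left general inverse $\sigma_k$ equations open.
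* In boundary cases, Fang–Ma [FM2] proved partial regularity for the $J$-equation, and Fu–Yau–Zhang–Zhang [FYZZ] obtained regularity results for dHYM.
* For unstable classes, Datar–Mete–Song [DMS] conjectured that the $J$- and dHYM equations have canonical weak solutions, and treated surfaces. Liu [Liu] settled the $J$-equation for Kähler classes in all dimensions. He also proved smoothness off an analytic set, uniqueness without a cone condition, and convergence of the $J$-flow.
* The Monge–Ampère equation in big classes was solved in [BEGZ].

Two recent preprints concern regularity for the Monge–Ampère equation in big classes [GM] and semistable Hessian type equations [FLZZ]. We do not use them and have not compared their statements with ours in detail. We claim no priority in those two cases. Our contribution is to remove semistability for the whole family of equations. To our knowledge, for $n\ge3$ and without symmetry assumptions, this was known only for the Monge–Ampère and $J$-equations.

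### 1.2. Results

A monic real polynomial $p(x)=\sum a_kx^k$ of degree $n$ is *right-Noetherian* [Lin] if each $p^{(k)}$, $k<n$, has a real root and the largest such roots satisfy $x_0\ge x_1\ge\dots\ge x_{n-1}$. It is *strictly* right-Noetherian if also $x_0>x_1$. For $\lambda\in\mathbb R^n$ put
$$p(\lambda)=\sum a_k\binom nk^{-1}\sigma_k(\lambda),\qquad \Gamma=\Gamma_p=\{\lambda:\partial_Ip(\lambda)>0\text{ for all }I\subset\{1,\dots,n\}\}.$$
Here $I=\emptyset$ is included.

For a real $(1,1)$-form $B$ with eigenvalues $\lambda$ relative to $\omega$, put $p(B)=p(\lambda)$. Thus $p(B)\omega^n=\sum a_kB^k\wedge\omega^{n-k}$. Let $K_x$ be the set of forms at $x$ with $\lambda\in\bar\Gamma$. Call $T$ *admissible* if $T_{ac}(x)\in K_x$ almost everywhere, and define
$$V=V_p(\alpha)=\sup\Big\{\int_X\langle p(T)\rangle:\ T\in\alpha\text{ admissible}\Big\}.$$

**Theorem A.** *Let $p$ be strictly right-Noetherian, and suppose that $\alpha$ contains an admissible current.*

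1. *We have $0\le V<\infty$. For every $0\le f\in L^1(\omega^n)$ with $\int f\omega^n=V$, there is a unique admissible $T\in\alpha$ with $\langle p(T)\rangle=f\omega^n$. It is also the only admissible current in $\alpha$ with $p(T_{ac})\ge f$ a.e.*
2. *If $\omega$ is Kähler, there is a proper analytic set $Z$, independent of $f$, such that $T$ is smooth on $X\setminus Z$ whenever $f$ is smooth.*
3. *If $\alpha$ is a limit of classes containing smooth admissible forms, then the hypothesis on $\alpha$ holds and $V=\sum a_k\alpha^k\beta^{n-k}$.*

This contains the main theorem of [M].

**Corollary B.** *In the boundary case, let $c_0\in L^1(\omega^n)$ satisfy*
$$\operatorname{ess\,inf}c_0>\min_{[0,\infty)}P,\qquad \int c_0\omega^n=\alpha^n-\sum_{k=1}^{n-1}c_k\alpha^k\beta^{n-k}.$$
*Then exactly one positive current in $\alpha$ solves (1.1). It is smooth off a proper analytic set if $\omega$ is Kähler and $c_0$ is smooth.*

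We now drop the boundary hypothesis. Assume that $c_1,\dots,c_{n-1}$ are not all zero and that $c_0\ge0$ is bounded and measurable. Set
$$Q(B)=\sum_{k=0}^{n-1}c_k\frac{B^k\wedge\omega^{n-k}}{B^n},\qquad \zeta=\inf_{T\in\alpha}\operatorname{ess\,sup}Q(T_{ac}),$$
where $Q(B)=+\infty$ unless $B>0$.

**Theorem C.** *Let $\alpha$ be any big class. Then $0<\zeta<\infty$, and the following hold.*

1. *Exactly one positive current $T\in\alpha$ with $T_{ac}>0$ a.e. satisfies*
$$\zeta\langle T^n\rangle=\sum_{k=0}^{n-1}c_k\langle T^k\rangle\wedge\omega^{n-k}.$$
*No cone condition is imposed. There is no such current if $\zeta$ is replaced by a smaller constant. In the situation of Corollary B, $\zeta=1$.*
2. *If $\omega$ is Kähler and $c_0$ is smooth, then $T$ is smooth off a proper analytic set.*
3. *Suppose that $\omega$ and $\alpha$ are Kähler and $c_0$ is constant. From any initial Kähler metric, the metrics of the mixed Hessian flow $\dot\varphi=1-Q(\theta_\varphi)$ converge to $T$ as currents, and locally smoothly off a proper analytic set.*

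For the dHYM equation, put $\Theta(B)=\sum\operatorname{arccot}\lambda_i$ and $\Theta_*=\inf_{T\in\alpha}\operatorname{ess\,sup}\Theta(T_{ac})$.

**Theorem D.** *Suppose $\Theta_*<\pi$. Then $\Theta_*>0$, and exactly one current $T\in\alpha$ has $\Theta(T_{ac})\le\Theta_*$ a.e. It solves*
$$\operatorname{Re}\langle(T+i\omega)^n\rangle=\cot\Theta_*\,\operatorname{Im}\langle(T+i\omega)^n\rangle .$$
*If $\omega$ is Kähler, $T$ is smooth off a proper analytic set.*

For the $J$-equation, $\zeta$ is Liu's analytic threshold, which he identifies with the birational minimal slope of [DMS]. We do not prove a birational formula for the other equations.

### 1.3. Method

The regularization theorems of [FM2, Liu] are designed for inverse-trace bounds. Those bounds are convex in the inverse matrix, and our conditions in general are not. Section 4 gives a different regularization, by suprema over balls whose radius is a Bergman kernel. Section 5 proves a weighted second-order estimate for all strictly right-Noetherian $p$. Section 7 produces strict subsolutions by a Hahn–Banach argument, inspired by Chiose [C], in place of mass concentration.

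## 2. The polynomial

Write $p_i=\partial_ip$, $D=\sum\partial_i$ and $\mathbf 1=(1,\dots,1)$. Taylor's formula reads
$$\partial_Ip(\lambda+v)=\sum_{J\cap I=\emptyset}\partial_{I\cup J}p(\lambda)\,v^J,\qquad v^J=\prod_{j\in J}v_j.$$
Hence $\Gamma$ is stable under adding nonnegative vectors, and so is connected. Moreover $\bar\Gamma=\{\partial_Ip\ge0\text{ for all }I\}$, each $\partial_Ip$ is nondecreasing on $\bar\Gamma$, and $p(\lambda+s\mathbf1)\ge s^n$ for $\lambda\in\bar\Gamma$ and $s\ge0$.

We use the following theorem.

**Lin's theorem** [Lin, Theorems 1.1 and 1.2]. *If $p$ is strictly right-Noetherian, of any degree, then $\{p(\lambda)>0\}$ has a connected component that is convex and lies in a translate of the positive orthant.*

This component is $\Gamma$. Indeed, it contains no ray in a negative coordinate direction. So $p_i>0$ on it, and it is stable under adding nonnegative vectors. Each $\partial_Ip$ is therefore nonnegative on it, and in fact positive, being harmonic and nonzero. Connectedness of $\Gamma$ gives equality.

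In particular $\Gamma=\bar\Gamma\cap\{p>0\}$. For small $\epsilon>0$, the polynomial $p+\epsilon$ is strictly right-Noetherian, so $\bar\Gamma_p\subset\Gamma_{p+\epsilon}$. Thus $p_i>0$ on $\bar\Gamma$.

Write $\lambda=(\lambda_1,\lambda')$ and $p=\lambda_1q(\lambda')+b(\lambda')$. The polynomial $q$ corresponds to $p'/n$. We have
$$\Gamma_p=\{\lambda:\lambda'\in\Gamma_q,\ p(\lambda)>0\},\tag{2.1}$$
since the right side is connected, contains $\Gamma_p$ and lies in $\{p>0\}$.

Replacing $p(x)$ by $p(x-M)$ and $T$ by $T+M\omega$, **we assume from now on that $x_{n-1}\ge0$.** Then $\Gamma\subset(0,\infty)^n$, and admissible currents are positive.

**Lemma 2.1.** *Let $N\ge1$ and $\delta>0$. There is $C=C(p,N)$ such that:*

* (a) *$1/p$ is convex on $\Gamma$.*
* (b) *On $\Gamma$, $\lambda_1p_1\ge p$, and $\lambda_1p_{1i}\ge p_i$ for $i\ne1$.*
* (c) *If $\lambda\in\Gamma$, $p(\lambda)\le N$ and $\lambda_1\ge C$, then $\lambda_1p_1\le C\lambda_1^{-1/(n-1)}Dp$.*
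* (d) *The set $(\bar\Gamma+\delta\mathbf1)\cap\{p\le N\}$ is bounded.*
* (e) *If $\lambda\in\bar\Gamma$ and $0<s\le1$, then $(\min(\lambda_i,Cs^{1-n})+ns)_i\in\Gamma$.*

*Proof.* (a) For large $M$, the polynomial $(n+1)\int_0^xp-M$ is strictly right-Noetherian. Its multi-affine form is $yp(\lambda)+\tilde b(\lambda)-M$, with $\tilde b$ independent of $M$. By Lin's theorem and (2.1), $(M-\tilde b)/p$ is convex on $\Gamma$. Divide by $M$ and let $M\to\infty$.

(b) Let $r$ be $p$ or $q$, and let $\mu\in\Gamma_r$. Suppose $r(0,\mu')>\epsilon>0$. Then the segment from $(0,\mu')$ to $\mu$ lies in $\{r>\epsilon\}$, hence in its component $\Gamma_{r-\epsilon}\subset\Gamma_r$. This is impossible, since $\Gamma_r$ lies in the open positive orthant. So $r-\mu_1r_1=r(0,\mu')\le0$, which gives both inequalities.

(c) The symmetric multi-affine polynomial $b$ is a linear combination of $q,Dq,\dots,D^{n-1}q$. For $\lambda\in\bar\Gamma$, the polynomial $s\mapsto q(\lambda'+s\mathbf1)$ is monic with nonnegative coefficients. Hence $0\le D^kq\le(n/s)^kq$ at $\lambda'+s\mathbf1$. For $0<s\le1$ this gives $|b|+N\le C_Ns^{1-n}q$ there. By (2.1),
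$$\mu:=(C_Ns^{1-n},\lambda'+s\mathbf1)\in\Gamma,\qquad p(\mu)\ge N.\tag{2.2}$$
If $\lambda\in\Gamma$ and $p(\lambda)\le N$, then (a) gives $\sum p_i(\lambda)(\mu_i-\lambda_i)\ge0$. Thus $(\lambda_1-C_Ns^{1-n})p_1\le sDp$. Choose $s$ with $C_Ns^{1-n}=\lambda_1/2$.

(d) On $\bar\Gamma+\delta\mathbf1$ we have $\delta Dp\le np$, again by nonnegativity of coefficients. Now use (b), (c) and symmetry.

(e) By (2.2), if we truncate one coordinate at $C_Ns^{1-n}$ and then add $s\mathbf1$, we land in $\Gamma$. Do this for each coordinate in turn. ∎

A symmetric convex function of the eigenvalues is a convex function of the Hermitian matrix. So $K_x$ is convex, and $-1/p$ is concave on its interior. By the min–max principle, admissibility is preserved when we add a semipositive form, multiply by a number $\ge1$, or decrease $\omega$.

## 3. Admissible currents and uniqueness

An *upper set* is a nonempty closed convex set $K$ of semipositive Hermitian matrices that is stable under adding semipositive matrices. It is the intersection of the half-spaces
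$$\operatorname{tr}(HB)\ge h_K(H):=\inf_{B'\in K}\operatorname{tr}(HB'),$$
where $H$ runs over a fixed countable dense set of positive definite matrices.

For psh $v$, the condition $(dd^cv)_{ac}\in K$ a.e. is therefore equivalent to the distributional inequalities $\operatorname{tr}(H\,dd^cv)\ge h_K(H)$ (compare [FM2, §2]). Each of these says that $v$ minus a quadratic is subharmonic in suitable linear coordinates.

Let $\vartheta$ be a smooth real $(1,1)$-form, not necessarily closed. Call a quasi-psh function $v$ *$\vartheta$-admissible* if $\vartheta+(dd^cv)_{ac}\in K_x$ a.e.

**Lemma 3.1.** *Let $\omega$ be Kähler.*

* (a) *Convex combinations and finite maxima of $\vartheta$-admissible functions are $\vartheta$-admissible. So is any supremum that is finite and continuous.*
* (b) *If $\tau\in C^2$ touches a $\vartheta$-admissible function from above at $x$, then $\vartheta+dd^c\tau\in K_x$.*
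* (c) *On compact subsets of a chart, the radial mollifications $v_r$ of a $\vartheta$-admissible $v$ satisfy $(1+\epsilon_r)(\vartheta+\epsilon_r\omega+dd^cv_r)\in K_x$, where $\epsilon_r\to0$.*

*Proof.* For constant $\omega$ and $\vartheta$, these are standard properties of subharmonic functions. In general, for $x,y$ in a small ball we have $(1+\epsilon)K_x\subset K_y$ and $\vartheta(x)\le\vartheta(y)+\epsilon\omega(y)$. Freeze the coefficients and let $\epsilon\to0$. ∎

**Lemma 3.2.** *Let $T_j\to T$ be positive $(1,1)$-currents. For a.e. $x$, the form $T_{ac}(x)$ lies in every upper set containing all cluster points of $T_{j,ac}(x)$.*

*Proof.* Fatou's lemma gives $\operatorname{tr}(HT_{ac})\ge\liminf\operatorname{tr}(HT_{j,ac})$ a.e., for all $H$ in our countable set. Since $H>0$, this finite lower limit is attained at a cluster point. ∎

The next lemma appears for Kähler currents in [Liu, §2].

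**Lemma 3.3.** *For a closed positive current $T$ on $X$, we have $\langle T^k\rangle_{ac}=T_{ac}^k$.*

*Proof.* Locally write $T=dd^cv$. We have
$$(dd^c\max(v_r,-j))^n\ge1_{\{v>-j\}}(dd^cv_r)^n,$$
and $dd^cv_r\to T_{ac}$ a.e. Bedford–Taylor convergence [BT] and Fatou's lemma give $\langle T^n\rangle\ge T_{ac}^n$.

Conversely, write $\langle T^n\rangle_{ac}=g\,d\mathrm{vol}$. The mixed Monge–Ampère inequality [BEGZ, Proposition 1.11] gives $T\wedge\gamma^{n-1}\ge g^{1/n}d\mathrm{vol}$ for each constant $\gamma>0$ with $\gamma^n=d\mathrm{vol}$. Take absolutely continuous parts and minimize over a countable dense set of $\gamma$. This gives $T_{ac}^n\ge g\,d\mathrm{vol}$.

For $k<n$, apply the case $k=n$ to $T+\sum s_i\gamma_i$, with constant forms $\gamma_i>0$, and compare coefficients in the $s_i$. ∎

Fix a Kähler form $\omega_X\ge\omega$ and put $\omega_s=\omega+s^n\omega_X$ for $0<s\le1$. There is $C_0$ such that
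$$T\text{ admissible for }\omega\ \Longrightarrow\ T+C_0s\,\omega_X\text{ admissible for }\omega_s.\tag{3.1}$$
Indeed, by min–max, the eigenvalues of $T_{ac}+Rs^n\omega_X$ relative to $\omega_s$ are at least $\min(\lambda_i,R)$. Take $R=Cs^{1-n}$, add $ns\omega_s$, and use Lemma 2.1(e).

**Lemma 3.4.** *A positive current $T\in\alpha$ is admissible if and only if $\langle p^{(j)}(T)\rangle\ge0$ for $0\le j<n$. In that case $\langle p(T)\rangle\ge p(T_{ac})\omega^n$.*

*Proof.* For a smooth form $B$, diagonalized at a point, $\langle p^{(j)}(B)\rangle$ is diagonal with coefficients $n!\,\partial_Ip(\lambda)$, $|I|=j$. With Lemma 3.3, this proves "if".

For "only if", first let $\omega$ be Kähler, and write $T=dd^cv$ locally. For large $R$, the bounded function $\max(v,R|z|^2-m)$ is $0$-admissible. Lemma 3.1(c) and Bedford–Taylor convergence prove the inequalities for this function. Restrict to $\{v>R|z|^2-m\}$, use plurifine locality, and let $m\to\infty$. For general $\omega$, use (3.1) and multilinearity, and let $s\to0$.

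The last assertion now follows from Lemma 3.3. ∎

The masses $\int\langle T^k\rangle\wedge\omega^{n-k}$ are bounded uniformly over positive $T\in\alpha$. This follows from $\int\langle(T+M\omega_X)^n\rangle\le(\alpha+M[\omega_X])^n$, valid when the class on the right is Kähler. So $0\le V<\infty$, and there is $C_1$ such that
$$\int_X(p+Dp)(T_{ac})\,\omega^n\le C_1\quad\text{for all admissible }T\in\alpha.\tag{3.2}$$

For $f\ge0$, the set $K_x(f)=\{B\in K_x:p(B)\ge f(x)\}$ is an upper set. Call $T\in\alpha$ an *$f$-subsolution* if $T_{ac}\in K_x(f)$ a.e. By Lemma 3.3, every admissible solution of $\langle p(T)\rangle=f\omega^n$ is an $f$-subsolution.

**Proposition 3.5.** *Suppose $\int f\omega^n=V$. Then every $f$-subsolution solves $\langle p(T)\rangle=f\omega^n$, and there is at most one.*

*Proof.* A subsolution satisfies $\langle p(T)\rangle\ge p(T_{ac})\omega^n\ge f\omega^n$, and the left side has mass at most $V$. So both inequalities are equalities.

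Let $T_1=\theta_{u_1}$ and $T_2=\theta_{u_2}$ be subsolutions. Put $w=\log(e^{u_1}+e^{u_2})$, $s=e^{u_1-w}$ and $g=u_1-u_2\in W^{1,1}(X)$. Mollify local potentials and apply Lemma 3.2 to get
$$(\theta_w)_{ac}\ge sT_{1,ac}+(1-s)T_{2,ac}+s(1-s)\,i\partial g\wedge\bar\partial g\quad\text{a.e.}$$
Thus $\theta_w$ is a subsolution. Since $p_i>0$ on $\bar\Gamma$, we have $p((\theta_w)_{ac})>f$ a.e. on $\{dg\ne0\}$. The first paragraph forces $dg=0$ a.e., so $g$ is constant. ∎

## 4. A barrier with analytic pole set

In Sections 4–6, $\omega$ is Kähler. A function is *strict* if it is $(\theta-\delta\omega)$-admissible for some $\delta>0$.

**Proposition 4.1.** *Suppose a strict function exists. Then there are a proper analytic set $Z$, a smooth function $\sigma:X\to[0,1]$ with zero set $Z$, a strict function $\psi\le0$ that is finite off $Z$, and $N\geq 1$, such that $e^{N\psi}$ is Lipschitz and $e^{N\psi}\le\sigma$.*

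### Tools

Choose finitely many charts $z_a$ onto the ball of radius $6$ such that the sets $U_a(1)$ cover $X$, where $U_a(r)=\{|z_a|<r\}$. Normalize Lebesgue measure so that unit balls have volume one. For quasi-psh $\varphi\le0$, set
$$\mathcal H_a[\varphi]=\Big\{g\in\mathcal O(U_a(5)):\int|g|^2e^{-2\varphi}\le1\Big\},\qquad G_a[\varphi]=\max_{g\in\mathcal H_a[\varphi]}|g|.$$
The function $G_a[\varphi]^2$ is the Bergman kernel on the diagonal. It is smooth, and its logarithm is psh. On $U_a(4)$, the functions $g$ and $G_a[\varphi]$ are bounded by $1$ and uniformly Lipschitz.

Suppose $\varphi$ is $A\omega$-psh and $k\ge1$. The following hold on $U_a(4)$, with $C$ depending only on $A$, $\omega$ and the charts:

* (B1) $e^{k\varphi}\le e^{Ck}G_a[k\varphi]$.
* (B2) $G_a[k\varphi](z)\le t^{-n}\exp(k\sup_{\mathbb B(z,t)}\varphi)$ for $0<t\le1$.
* (B3) $G_a[2k\varphi]\le e^{Ck}G_a[k\varphi]^2$.
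* (B4) $G_a[k\varphi]\le e^{Ck}G_b[k\varphi]$ on $U_a(4)\cap U_b(4)$.

These are the standard estimates of Demailly approximation [D, §3], [DPS, §2], applied to $\varphi+C|z_a|^2$. Estimates (B1) and (B3) come from Ohsawa–Takegoshi extension from a point and from the diagonal. Estimate (B2) is the mean value inequality. For (B4) at a point $x$, cut off $g$ in a ball of fixed size about $x$, and solve $\bar\partial$ on $U_b(5)$ with weight $2k(\varphi+C|z_b|^2)+2n\log|z_b-z_b(x)|$.

We also need two results on the mass $m(u)=\int\langle(A\omega+dd^cu)^n\rangle$. Let $u\le v$ be $A\omega$-psh.

* (M1) [WN] We have $m(u)\le m(v)$.
* (M2) [DDL, Lemma 4.3] If $0<\eta<1$ and $m(u)>(1-\eta^n)m(v)$, there is an $A\omega$-psh function $w$ with $(1-\eta)v+\eta w\le u$.

Finally, suppose functions $h_a$ on $U_a(3)$ satisfy $h_a\le h_b+c$ on overlaps. Their *gluing* is $\max_a(h_a-c|z_a|^2)$. Indices with $|z_a|\ge2$ can be discarded, so the gluing is locally the maximum of a fixed finite family.

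### Proof of Proposition 4.1

Let $\phi\le0$ be $(\theta-2\delta\omega)$-admissible, and let $\eta>0$ be small. Constants $C$ are independent of $\eta$ and of all later choices. Constants $C'$ may depend on those choices.

**Step 1: choice of a weight.** By (B4), the functions $k^{-1}\log G_a[k\phi]$ glue to a function $\phi_k\le0$, which differs from them by at most $C$ on $U_a(4)$. Fix $A$ such that $A\omega\ge\theta$ and $A\omega+dd^c\phi_k\ge\omega$ for all $k$.

By (B3), $\phi_{2k}\le\phi_k+C$. By (M1), the masses of $\phi_{2^j}$ decrease to a positive limit. Take a large power of two $k$, and then a power of two $m$ with $l:=\eta m\ge k$. By (M2), there is an $A\omega$-psh function $w\le0$ with $\phi_m\ge\phi_k+\eta w-C'$. The function $\varphi=\phi+w$ is $2A\omega$-psh, and
$$\phi_m\ge\phi_k+\eta\varphi-C'.\tag{4.1}$$

Put $G_a=G_a[l\varphi]$. Since $l\varphi\le k\phi$, we have $G_a\le G_a[k\phi]$. By (B4) and (B1), the sets $\{G_a=0\}$ define a proper analytic set $Z$. Put $\sigma=\sum\xi_aG_a^2$, where $(\xi_a)$ is a partition of unity subordinate to $(U_a(1))$.

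**Step 2: small slopes at small radii.** Let $\rho_a$ be a local potential of $\theta-2\delta\omega$. Put
$$v_a=\rho_a+\phi,\qquad M_a(z,t)=\sup_{|y-z|\le t}v_a(y).$$
The function $M_a$ is convex and nondecreasing in $\log t$.

Let $z\in U_a(3)\setminus Z$ and $0<t\le cG_a(z)$, with $c$ small. The Lipschitz function $G_a[k\phi]\ge G_a$ varies by at most a bounded factor on $\mathbb B(z,t)$. Hence $|\phi_k-\phi_k(z)|\le C$ there, and (B1) gives
$$M_a(z,t)\le\phi_k(z)+C'.$$
For a lower bound, use (B2) for $m\phi$, then (4.1), then (B2) for $l\varphi$ together with $G_a(z)\ge t$:
$$\begin{aligned}M_a(z,t)&\ge\sup_{\mathbb B(z,t/2)}\phi_m+\tfrac nm\log t-C'\\&\ge\phi_k(z)+\eta\sup_{\mathbb B(z,t/2)}\varphi+\tfrac nm\log t-C'\\&\ge\phi_k(z)+\tfrac{2n+1}m\log t-C'.\end{aligned}$$

Now suppose $\sqrt t\le cG_a(z)$. By convexity, the slope of $M_a$ at $\log t$ is at most that of the chord from $\log t$ to $\log\sqrt t$. This is at most $(4n+2)/m+C'/|\log t|$. So there is $\epsilon_0>0$ such that
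$$0\le M_a(z,t')-M_a(z,t)\le\frac{4n+3}m\log\frac{t'}t\qquad\text{for }0<t\le t'\le\epsilon_0G_a(z)^2.\tag{4.2}$$

**Step 3: regularization.** Take $\epsilon>0$ small in terms of all previous choices. On $U_a(3)\setminus Z$, define
$$t_a=\epsilon G_a^2,\qquad h_a(z)=M_a(z,t_a(z))+\tfrac1m\log G_a(z)-\rho_a(z).$$
Since $t_a$ is $1$-Lipschitz, $\mathbb B(z',t_a(z'))\subset\mathbb B(z,t_a(z)+2|z-z'|)$. By (4.2), $h_a$ is locally Lipschitz, with $|\nabla h_a|\le C'/\sigma$.

The function $M_a(z,t_a(z))$ is the supremum of $v_a\circ\Phi$ over the holomorphic maps
$$\Phi(z)=z+\epsilon g(z)^2\xi,\qquad g\in\mathcal H_a[l\varphi],\quad \xi\in\mathbb C^n,\ |\xi|\le1.$$
These maps are uniformly $C^1$-close to the identity, so $(1+\eta)\Phi^*\omega\ge\omega$. Hence each $(1+\eta)v_a\circ\Phi$ is $0$-admissible. By Lemma 3.1(a), $(1+\eta)h_a$ is $(1+\eta)(\theta-2\delta\omega)$-admissible.

**Step 4: gluing.** By (B4), the ball of radius $t_a(z)$ about $z$ in chart $a$ lies in the ball of radius $e^{Cl}t_b(z)$ in chart $b$. For small $\epsilon$, (4.2) and (B4) give
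$$h_a\le h_b+Cl/m+Ce^{Cl}\epsilon\le h_b+C\eta.$$
Let $h$ be the gluing. Off $Z$, the function $(1+\eta)h$ is $(\theta-2\delta\omega+C\eta\omega)$-admissible. Since $C$ is independent of $\eta$, we may assume $C\eta\le\delta$.

Choose $C'$ so that $\psi=(1+\eta)(h-C')$ satisfies $\psi\le\frac1{2m}\log\sigma$. Extended by $-\infty$ on $Z$, this function is quasi-psh and strict. Take $N=2m$. Then $e^{N\psi}\le\sigma$, and $e^{N\psi}$ has bounded gradient off $Z$. It is continuous and vanishes on $Z$, so it is Lipschitz on $X$. ∎

## 5. A priori estimates

The first lemma adapts the Alexandrov–Bakelman–Pucci argument of Błocki and Székelyhidi [S] to singular subsolutions.

**Lemma 5.1.** *Let $-N\omega\le\vartheta\le N\omega$, and let $\psi$ be $(\vartheta-\delta\omega)$-admissible. Let $u$ be smooth, and put $\chi=\vartheta+dd^cu$ and $\mu=\min(u-\psi)$. For continuous $\hat\psi\ge\psi$ and $\eta>0$, set*
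$$E=\{x:\ u\le\hat\psi+\mu+\eta,\quad\chi-\tfrac\delta2\omega\in K_x\}.$$
*Then $\int_E(1+\operatorname{tr}_\omega\chi)^{2n}\omega^n\ge c>0$, where $c$ depends only on $X,\omega,N,\delta,\eta$.*

*Proof.* Work in a coordinate unit ball of uniformly bounded geometry, centered at a minimum point of $u-\psi$. Decrease $\eta$ so that $\eta\,dd^c|z|^2\le\delta\omega/4$.

Put $v=u-\psi_r+\eta|z|^2$. As $r\to0$, we have $v(0)\to\mu$, and $v\ge\mu+\eta-o(1)$ on the boundary. So for each linear function $y$ of norm less than $\eta/4$, the function $v-y$ has an interior minimum. Let $E_r$ be the set of these minimum points. The area formula gives
$$c\eta^{2n}\le\int_{E_r}\det\nabla^2v.$$

On $E_r$ we have $v\le v(0)+\eta/4$ and $\nabla^2v\ge0$. The first inequality gives $u\le\hat\psi+\mu+\eta$ for small $r$. The second, with Lemma 3.1(c), gives
$$(1+\epsilon_r)(\chi-\tfrac{3\delta}4\omega+\epsilon_r\omega)\in K_x.$$
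Since $\chi$ is a fixed smooth form, $E_r\subset E$ for small $r$. Finally $\Delta\psi_r\ge-C$, so on $E_r$ we have $\det\nabla^2v\le(\Delta v)^{2n}\le C(1+\operatorname{tr}_\omega\chi)^{2n}$. ∎

**Lemma 5.2.** *Let $v\le0$ be smooth and psh near the closed unit ball, and let $\Lambda\ge16$. Suppose that $v(0)\ge-N\log\Lambda$ and that $\Delta v\le N\Lambda e^{N(v-v(0))_+}$ for $|z|\le\Lambda^{-1/2}$. Then $|\nabla v(0)|\le C(n,N)\Lambda^{1/2}$.*

*Proof.* Let $m(s)$ and $a(s)$ be the maximum and the mean of $v-v(0)$ on $\{|z|=s\}$. Then $0\le a\le m$.

Let $s\le\Lambda^{-1/2}$. Convexity of $m$ in $\log s$ gives $m(2s)-m(s)\le2N$. The Poisson inequality for the nonnegative superharmonic function $m(2s)+v(0)-v$ gives
$$m(2s)-m(s)\ge c_n\big(m(2s)-a(2s)\big).$$
So $m(s)\le a(s)+C$ for $s\le\Lambda^{-1/2}$. Green's formula then yields $a(s)\le Cs^2\Lambda e^{Na(s)}$.

Since $a$ is continuous and $a(0)=0$, it follows that $a(s_0)\le1$ for $s_0=c\Lambda^{-1/2}$ with $c$ small. On the ball of radius $s_0$ we have $0\le\Delta v\le C\Lambda$. On its boundary, the mean of $|v-v(0)|$ is at most $2m(s_0)\le C$. The Green–Poisson representation gives $|\nabla v(0)|\le C(s_0^{-1}+s_0\Lambda)$. ∎

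From now on, eigenvalues are ordered so that $\lambda_1$ is the largest. For a smooth symmetric function $F$ of the eigenvalues of $\chi$, let $L$ be the linearization of $u\mapsto F(\vartheta+dd^cu)$. In normal coordinates that diagonalize $\chi$, we have $L=\sum F_i\partial_i\partial_{\bar i}$. Put $\mathcal F=\sum F_i$ and $S_{ij}=\nabla_1\chi_{i\bar j}$. We use the standard formula
$$\partial_1\partial_{\bar1}F(\chi)=\sum_iF_i\nabla_{\bar1}\nabla_1\chi_{i\bar i}+\sum_{i,j}F_{ij}S_{ii}\overline{S_{jj}}+\sum_{i\ne j}\frac{F_i-F_j}{\lambda_i-\lambda_j}|S_{ij}|^2.\tag{5.1}$$
The quotients are understood as limits when eigenvalues coincide.

**Proposition 5.3.** *Let $-N\omega\le\vartheta\le N\omega$ and $\|\log f\|_{C^2}\le N$. Let $u$ be smooth and $\vartheta$-admissible, with $\sup u=0$, and suppose $\chi=\vartheta+dd^cu$ solves $p(\chi)=f$. Let $\psi\le0$ be $(\vartheta-\delta\omega)$-admissible.*

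* (a) *We have $u\ge\psi-C$, where $C=C(X,\omega,p,\delta,N)$.*
* (b) *Suppose also that $e^{N\psi}$ is $N'$-Lipschitz and $|\nabla\vartheta|+|\nabla^2\vartheta|\le N'e^{-N\psi}$. Then $\chi\le Ce^{-C\psi}\omega$, where $C$ now depends also on $N'$.*

*Proof.* (a) Apply Lemma 5.1 with $\hat\psi=0$ and $\eta=1$. By Lemma 2.1(d), $\chi$ is bounded on $E$. So $u\le\mu+1$ on a set of definite volume. Since $\|u\|_{L^1}\le C$, we get $\mu\ge-C$.

(b) Add a bounded constant to $u$ so that $\psi\le u\le C$. With $\kappa=\delta/(2N)$, the function $(1+\kappa)\psi$ is $(\vartheta-\frac\delta2\omega)$-admissible. For $A\ge4N/\kappa$, let $x_0$ maximize
$$W=\log\lambda_1-A\big(u-(1+\kappa)\psi\big).$$
Put $\Lambda=\lambda_1(x_0)$. It suffices to bound $W(x_0)$. Since $W\le\log\lambda_1+A\kappa\psi$, we may assume that $W(x_0)\ge0$ and that $\Lambda$ is large. Then
$$e^{-N\psi(x_0)}\le\Lambda^{1/4}.$$
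Below, $C$ is independent of $A$, while $C_A$ may depend on it.

*Gradient bound at $x_0$.* Use normal coordinates that diagonalize $\chi(x_0)$. On the ball of radius $\Lambda^{-1/2}$ we have $e^{N\psi}\ge\frac12\Lambda^{-1/4}$, so $\psi$ is $C\Lambda^{1/4}$-Lipschitz there. Maximality of $W$ gives $\lambda_1\le C_A\Lambda e^{A(u-u(x_0))}$ on this ball. Also $u(x_0)\ge-C\log\Lambda$. Apply Lemma 5.2 to $u+C|z|^2$ minus a constant, after a fixed rescaling. We obtain $|\nabla u(x_0)|\le C_A\Lambda^{1/2}$.

Put $\ell=\chi_{1\bar1}/\omega_{1\bar1}$. Then $\ell\le\lambda_1$, with equality at $x_0$. Up to a constant, $u-A^{-1}\log\ell$ touches $(1+\kappa)\psi$ from above at $x_0$. Its gradient there is therefore at most $C\Lambda^{1/4}$, so
$$|\nabla\ell(x_0)|\le C_A\Lambda^{3/2}.\tag{5.2}$$

*Upper bound for $L\log\ell$.* Take $F=-1/p$. By Lemma 3.1(b), the form
$$B=\chi-A^{-1}dd^c\log\ell-\tfrac\delta4\omega$$
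lies in $K_{x_0}+\frac\delta4\omega$. Hence $F(B)\ge-(4/\delta)^n$. By concavity, $F(B)\le F(\chi)+dF_\chi(B-\chi)$, and $F(\chi)<0$. Therefore
$$L\log\ell\le-\tfrac{A\delta}4\mathcal F+CA.\tag{5.3}$$

*Lower bound for $L\log\ell$.* We have $(F_i-F_j)/(\lambda_i-\lambda_j)=-p_{ij}/p^2<0$. By Lemma 2.1(b), $p_{1i}/p^2\ge F_i/\Lambda$. At $x_0$ we also have $|\nabla\vartheta|+|\nabla^2\vartheta|\le C\Lambda^{1/4}$. Commuting derivatives gives
$$S_{i1}=\partial_i\ell+O(\Lambda^{1/4}),\qquad\nabla_{\bar1}\nabla_1\chi_{i\bar i}=\partial_i\partial_{\bar i}\ell+O(\Lambda).$$
Thus (5.1), concavity and the equation give
$$L\ell\ge-C-C\Lambda\mathcal F+\Lambda^{-1}\sum_{i>1}F_i|S_{i1}|^2.$$
By (5.2), $|S_{i1}|^2\ge|\partial_i\ell|^2-C_A\Lambda^{7/4}$. It follows that
$$L\log\ell\ge-C-C\mathcal F-C_A\Lambda^{-1/4}\mathcal F-C_A\Lambda F_1.\tag{5.4}$$

Lemma 2.1(b),(c) give $c\le\Lambda F_1\le C\Lambda^{-1/(n-1)}\mathcal F$. Combine (5.3) and (5.4) and divide by $\mathcal F$:
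$$\tfrac{A\delta}4\le C+C_A\big(\Lambda^{-1/4}+\Lambda^{-1/(n-1)}\big).$$
Fix $A$ with $A\delta/4\ge C+1$. Then $\Lambda$ is bounded, and so is $W(x_0)$. ∎

Where $u$ and $\chi$ are bounded, the eigenvalues stay in a compact subset of $\Gamma$. There the equation is concave and uniformly elliptic. The complex Evans–Krylov estimate [TWWY] and Schauder theory then give interior bounds of all orders.

## 6. Solving the equation when a strict function exists

**Proposition 6.1.** *Suppose a strict function exists, and let $Z$ be as in Proposition 4.1. For each smooth $f>0$ there are $b\in\mathbb R$ and an admissible $T\in\alpha$, smooth off $Z$, such that*
$$\langle p(T)\rangle=e^bf\omega^n,\qquad e^b\int f\omega^n=V.$$
*If a smooth strict function exists, then $V=\sum a_k\alpha^k\beta^{n-k}$.*

*Proof.* Take $\psi$ and $\sigma$ from Proposition 4.1, with $\psi$ being $(\theta-\delta\omega)$-admissible. Choose $M>0$ such that $\theta+(M-\delta)\omega$ is admissible. For $\epsilon>0$ and $t\in[0,1]$, put
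$$h_\epsilon=\frac{2M\epsilon}{\epsilon+\sigma},\qquad\vartheta_t=\theta+\big(2M(1-t)+th_\epsilon\big)\omega.$$

**Step 1: fixed $\epsilon$.** We seek a smooth $\vartheta_t$-admissible function $u$ and a constant $b$ with
$$p(\vartheta_t+dd^cu)=e^b\,p(\vartheta_0)^{1-t}f^t.$$
At $t=0$, take $u=0$ and $b=0$. The linearization of the logarithm of the equation has the form $(v,c)\mapsto Lv-c$, with $v$ taken modulo constants. It has index zero and is injective by the maximum principle. So the set of solvable $t$ is open.

At a maximum of $u$, the left side is at most $C$. At a minimum of $u-\psi$, it is at least $\delta^n$ by Lemma 3.1(b). Hence $|b|\le C$, uniformly in $t$ and $\epsilon$.

On $\{\sigma<\epsilon\}$ we have $h_\epsilon>M$, so constants are $(\vartheta_t-\delta\omega)$-admissible there. For large $j$, the function $\max(\psi,-j)$ equals $\psi$ near $\{\sigma\ge\epsilon\}$. It is therefore $(\vartheta_t-\delta\omega)$-admissible on $X$. Proposition 5.3, applied with this bounded barrier, gives closedness. We obtain a solution $(u_\epsilon,b_\epsilon)$ at $t=1$, normalized by $\sup u_\epsilon=0$.

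**Step 2: $\epsilon\to0$.** Uniformly in $\epsilon$,
$$0\le h_\epsilon\le2M,\qquad|\nabla h_\epsilon|+|\nabla^2h_\epsilon|\le C\sigma^{-2}\le Ce^{-2N\psi}.$$
So Proposition 5.3 applies uniformly with the barrier $\psi$, after increasing $N$. Along a subsequence, $b_\epsilon\to b$, and $u_\epsilon\to u$ in $L^1(X)$ and in $C^\infty_{loc}(X\setminus Z)$. Since $h_\epsilon\to0$ off $Z$, the current $T=\theta_u$ is admissible and solves the equation. Proposition 5.3(a) also gives
$$u\ge\phi-C_\phi\quad\text{for every strict function }\phi.\tag{6.1}$$

**Step 3: the mass is maximal.** Let $\theta_v$ be admissible. Fix $\kappa>0$ such that $(1+\kappa)\psi$ is strict. For $0<s<1$, put
$$v_s=(1-s)v+s(1+\kappa)\psi.$$
Applying (6.1) to $(1-s)v+s\psi$ gives $v_s\le u+C_s+s\kappa\psi$.

The $\theta$-admissible function $w_j=\max(v_s+j,u)$ is locally bounded on $X\setminus Z$. It equals $u$ outside a compact subset of $X\setminus Z$. By plurifine locality, Lemma 3.4 and Stokes' theorem,
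$$\int_{\{v_s+j>u\}}\langle p(\theta_{v_s})\rangle\le\int_X\langle p(\theta_{w_j})\rangle=\int_X\langle p(T)\rangle.$$
Let $j\to\infty$, and then let $s\to0$ using multilinearity. This shows that $\int\langle p(T)\rangle=V$.

If a smooth strict function exists, use it as $\psi\le0$, with $\sigma=1$ and $Z=\emptyset$. Then $T$ is smooth, and its mass is cohomological. ∎

## 7. Proof of Theorem A

We again allow $\omega$ to be semipositive.

**Part (1).** By Proposition 3.5, it suffices to find an $f$-subsolution. If $V=0$, any admissible current will do.

Let $\alpha_s=\alpha+(C_0+1)s[\omega_X]$, and let $V_s$ be $V_p(\alpha_s)$ computed with $\omega_s$. By (3.1), strict functions exist for $(\alpha_s,\omega_s)$. By (3.1) and multilinearity, $\liminf_{s\to0}V_s\ge V$. So it is enough to prove that, for $f\geq0$,
$$0<\int f\omega^n\le\liminf_{s\to0}V_s\quad\Longrightarrow\quad\alpha\text{ contains an }f\text{-subsolution}.\tag{7.1}$$

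Choose smooth $f_j>0$ converging to $f$ in $L^1(\omega^n)$ and a.e. Then choose $s_j\to0$ such that $\int f_j\omega_{s_j}^n\to\int f\omega^n$. Proposition 6.1 gives currents $T_j\in\alpha_{s_j}$ solving the equation for $\omega_{s_j}$ with density $e^{b_j}f_j$. Here $\liminf b_j\ge0$.

Pass to a weak limit $T\in\alpha$. At a.e. $x$, every cluster point of $T_{j,ac}(x)$ lies in $K_x(f)$. Lemma 3.2 proves (7.1).

**Part (3).** Let $\chi_i$ be smooth admissible forms with $[\chi_i]\to\alpha$. Any weak limit is admissible by Lemma 3.2.

Choose smooth forms $\gamma_i\in\alpha-[\chi_i]$ tending uniformly to zero. For fixed $s$ and large $i$, the form $\chi_i+\gamma_i+(C_0+1)s\omega_X$ provides a smooth strict function for $(\alpha_s,\omega_s)$. By Proposition 6.1,
$$V_s\to I:=\sum a_k\alpha^k\beta^{n-k}.$$
Hence $0\le V\le I$. If $I>0$, apply (7.1) to the constant $f=I/\beta^n$. Lemma 3.4 then gives $V\ge I$.

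Part (2) and the applications rest on the following consequence of (1).

**Lemma 7.1.** *If $f\ge0$ and $\int f\omega^n<V$, there are $\delta>0$ and $T\in\alpha$ such that $T_{ac}-\delta\omega\in K_x(f)$ a.e.*

*Proof.* For $B\in K_x(f)$, define the concave function
$$d(B)=\max\{s\in[0,1]:B-s\omega\in K_x(f)\}.$$
If $d(B)<1$, then $p(B-d(B)\omega)=f$, so $p(B)-f\le d(B)\,Dp(B)$. In all cases, $d\ge(p-f)/(p+Dp)$.

Put $\kappa=V-\int f\omega^n$ and $\delta=\kappa/C_1$. Given $g\ge0$ with $\int g\omega^n=1$, let $T_g$ be the solution with density $f+\kappa g$. By Cauchy–Schwarz and (3.2),
$$\int d(T_{g,ac})\,g\,\omega^n\ge\kappa\int\frac{g^2\,\omega^n}{(p+Dp)(T_{g,ac})}\ge\delta.\tag{7.2}$$

Let $\mathcal S$ be the set of $h\in L^2(\omega^n)$ such that $h\le d(T_{ac})$ a.e. for some $f$-subsolution $T$. This set is nonempty and convex. It is also closed: given $h_j\to h$, pass to a subsequence with $h_j\to h$ a.e. and $T_j\to T$, and apply Lemma 3.2 to the upper sets $K_x(f)+h_+(x)\omega$.

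Suppose the constant $\delta$ is not in $\mathcal S$. By Hahn–Banach, there is $0\neq g\in L^2$ with
$$\sup_{h\in\mathcal S}\int hg\,\omega^n<\delta\int g\,\omega^n.$$
Since $\mathcal S$ is stable under subtracting nonnegative $L^2$ functions, $g\ge0$. After normalizing $g$, this contradicts (7.2). ∎

**Part (2).** Fix $\epsilon>0$ such that $\tilde p=p+\epsilon$ is strictly right-Noetherian. Clearly $V_{\tilde p}\ge V_p+\epsilon\beta^n$. The $\tilde p$-solution with constant density therefore has density at least $\epsilon$, so it is $p$-admissible. Hence
$$V_{\tilde p}=V_p+\epsilon\beta^n>0.$$
Lemma 7.1, applied to $\tilde p$ and the zero density, gives a strict function for $\tilde p$. Apply Proposition 6.1 to $\tilde p$ and $f+\epsilon$. The mass identity forces $b=0$. The resulting current is $p$-admissible, solves $\langle p(T)\rangle=f\omega^n$, and is smooth off a set $Z$ independent of $f$. By uniqueness, it is the solution from (1). ∎

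## 8. The gMA and dHYM equations

For $k<n$, the function $P^{(k)}(x)/x^{n-k}$ is nondecreasing on $(0,\infty)$, and $P^{(k)}(0)\le0$. So $P^{(k)}$ has a largest real root $x_k\ge0$, and $P^{(k)}\le0$ on $[0,x_k]$. Integrating gives $x_{k-1}\ge x_k$. Therefore $P-s$ is strictly right-Noetherian whenever
$$s>s_*:=P(x_1)=\min_{[0,\infty)}P.$$
If one of $c_1,\dots,c_{n-1}$ is positive, then $s_*<0$.

For $J\ne\emptyset$, put $b_J=c_{n-|J|}/\binom n{|J|}$. For $\lambda>0$ and $I\ne\emptyset$,
$$Q=\sum_{J\neq\emptyset}b_J\lambda^{-J},\qquad\partial_IP=\lambda^{I^c}\Big(1-\sum_{\emptyset\ne J\subset I^c}b_J\lambda^{-J}\Big).\tag{8.1}$$

**Proof of Corollary B.** Choose $s\in(s_*,\operatorname{ess\,inf}c_0)$, and put $p=P-s$ and $f=c_0-s$.

As in [M], the numerical criterion [DP, FM1] gives Kähler forms $\chi_i\in\alpha_i$ that solve the approximating gMA equations with constant zeroth coefficient and satisfy the strict cone condition. These constants tend to the mean of $c_0$, which exceeds $s$. Since $c_{k,i}\ge c_k$ and $\omega_i\ge\omega$, formula (8.1) shows that $\chi_i$ is admissible for $(p,\omega)$ when $i$ is large.

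Theorem A(3) gives $V=\int f\omega^n$. By Lemma 3.4, the positive solutions of (1.1) are exactly the admissible solutions of $\langle p(T)\rangle=f\omega^n$. Apply Theorem A. ∎

When some $c_k>0$ with $k\geq1$, our range of $c_0$ contains the range $c_0>-\varepsilon$ of [M]. Indeed, [M, Proposition 2.1(i)] requires $1-(P(x)-c)/x^n$ to be nonincreasing for $x\ge x_1$ whenever $c>-\varepsilon$. Differentiating at $x_1$ gives $c\ge s_*$.

**Proof of Theorem C(1),(2).** For $t>0$ and small $\epsilon>0$, put
$$p=x^n-t^{-1}\sum_{k=1}^{n-1}c_kx^k+\epsilon,\qquad f=c_0/t+\epsilon.\tag{8.2}$$
Then $p$ is strictly right-Noetherian, and (8.1) gives $K_x(f)=\{Q\le t\}$. In particular, this is an upper set.

Since $\alpha$ contains a Kähler current, $\zeta<\infty$. If $c_k>0$ and $Q\le t$, then $\lambda_1\ge(c_k/t)^{1/(n-k)}$. Since $\int T_{ac}\wedge\omega^{n-1}\le\alpha\beta^{n-1}$, we get $\zeta>0$. By weak compactness and Lemma 3.2, the infimum defining $\zeta$ is attained. Take $t=\zeta$ in (8.2). Lemma 3.4 gives $\int f\omega^n\le V$.

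For each $\delta>0$ there is $\eta>0$ such that
$$Q(B)\le\zeta\quad\Longrightarrow\quad Q(B+\delta\omega)\le\zeta-\eta.\tag{8.3}$$
To see this, choose $R$ so large that the terms of $Q$ involving only eigenvalues $\ge R$ sum to at most $\zeta/2$. Adding $\delta\omega$ multiplies every other term by at most $R/(R+\delta)$.

If $\int f\omega^n<V$, then Lemma 7.1 and (8.3) contradict the definition of $\zeta$. So $\int f\omega^n=V$. By Theorem A, exactly one current satisfies $Q(T_{ac})\le\zeta$. It solves the equation and has the stated regularity.

By Lemma 3.3, any positive solution with constant $t$ and $T_{ac}>0$ a.e. has $Q(T_{ac})=t$. This proves uniqueness for $t=\zeta$ and nonexistence for $t<\zeta$.

In the situation of Corollary B, Theorem A(1) shows that the solution of (1.1) is the only current with $Q(T_{ac})\le1$. It has $Q(T_{ac})=1$, so $\zeta=1$. ∎

**Proof of Theorem D.** For $0<t<\pi$, put
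$$p_t(x)=\operatorname{Re}(x+i)^n-\cot t\,\operatorname{Im}(x+i)^n.$$
Here $x_k=\cot(t/(n-k))$, so $p_t$ is strictly right-Noetherian. Also
$$p_t(\lambda)=\frac{\sin(t-\Theta(\lambda))}{\sin t}\prod_j|\lambda_j+i|,$$
so $\bar\Gamma_{p_t}=\{\Theta\le t\}$.

The bound $\Theta(T_{ac})\le t$ implies $T\ge\cot t\,\omega$. Integrating against $\omega^{n-1}$ shows that $\Theta_*>0$. After adding a fixed multiple of $\omega$, weak compactness and Lemma 3.2 show that the infimum is attained.

If $\Theta_*/2\le\Theta(B)\le\Theta_*$, the least eigenvalue of $B$ lies in $[\cot\Theta_*,\cot(\Theta_*/2n)]$. So (8.3) holds with $(\Theta,\Theta_*)$ in place of $(Q,\zeta)$. By Lemma 7.1 and minimality of $\Theta_*$, we have $V=0$ for $p=p_{\Theta_*}$. Apply Theorem A with $f=0$. ∎

## 9. Convergence of the flow

We prove Theorem C(3). The outline follows Liu's treatment of the $J$-flow [Liu], and Step 3 is a weighted estimate in the style of [SW]. The new inputs are Theorem A and Proposition 4.1.

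The flow exists for all time [CS, Proposition 13]. Put $u_t=\varphi_t-(1-\zeta)t$ and $\chi_t=\theta_{u_t}$, so that
$$\dot u=\zeta-Q(\chi_t).$$
Let $a(t)$ be the mean of $u_t$, and put $\tilde u_t=u_t-a(t)$. Then $\tilde u_t\le C$ and $\|\tilde u_t\|_{L^1}\le C$. In this section $F=-Q$.

**Step 1: weak convergence.** Since $(\partial_t-L)\dot u=0$, we have $0<Q(\chi_t)\le C_2$. By (8.1), $Q$ is log-convex. Hence
$$(\partial_t-L)\ddot u=-Q''(\dot\chi,\dot\chi)\le-\ddot u^2/C_2.$$
The maximum principle gives $\ddot u\le C_2/t$, and so
$$u_{t+h}\le u_t+h\dot u_t+C_2h^2/t\qquad(|h|\le t/2).\tag{9.1}$$

Write $T=\theta_v$, and let $\epsilon>0$. On $X\times[0,t_1]$, the function $v-u_t-\epsilon t$ cannot attain its maximum at a positive time. At such a point we would have $\dot u\le-\epsilon$, whereas Lemma 3.1(b), applied to $p-f$ from (8.2), gives $Q(\chi_t)\le\zeta$. Thus $u_t\ge v-C$, and $a(t)\ge-C$.

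By convexity, the time average $\bar\chi_t=t^{-1}\int_0^t\chi_s\,ds$ satisfies
$$Q(\bar\chi_t)\le\zeta-(u_t-u_0)/t.$$
Suppose $a(t_j)/t_j\to c>0$ for some $t_j\to\infty$. Along a subsequence, the right side tends to $\zeta-c$ a.e. Lemma 3.2 then contradicts the definition of $\zeta$. Since $\dot u$ is bounded, we conclude that $u_t/t\to0$ in $L^1$.

Apply (9.1) with $h=\pm\epsilon t$. Letting $t\to\infty$ and then $\epsilon\to0$ gives $\dot u_t\to0$ in $L^1$. In particular $a'(t)\to0$. By Lemma 3.2, every weak limit of $\chi_t$ has $Q\le\zeta$ a.e., so it equals $T$.

**Step 2: a lower bound for $\tilde u$.** Take $p,f$ from (8.2) with $t=\zeta$. Since $V>0$, Lemma 7.1 and Proposition 4.1 give a $(\theta-\delta\omega)$-admissible function $\psi\le0$, locally bounded off a proper analytic set $Z$. There are $R,\eta>0$ such that
$$B\in K_x+\tfrac\delta2\omega,\quad\lambda_1(B)\ge R\quad\Longrightarrow\quad Q(B)\le\zeta-\eta.\tag{9.2}$$
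Indeed, Lemma 2.1(d) gives $B-\frac\delta4\omega\in K_x(f)$ for large $R$, and then (8.3) applies.

Choose $t_0\ge2$ such that $|a'(t)|\le\eta/4$ and $C_2/t\le\eta/4$ for $t\ge t_0-1$. Let $\mu$ be the minimum of $\tilde u-\psi$ on $X\times[0,t_1]$. If it is attained at a time $t\le t_0$, it is bounded below independently of $t_1$.

Otherwise, apply Lemma 5.1 to $\tilde u_t$, with tolerance $\eta/4$ and $\hat\psi=\min(0,\tilde u_{t-1}-\mu)$. On $E$ we have
$$\tilde u_t\le\mu+\eta/4,\qquad u_t-u_{t-1}\le\eta/2.$$
By (9.1) with $h=-1$, we get $\dot u_t<\eta$ on $E$. By (9.2), $\chi_t\le R\omega$ there. So $E$ has definite volume, and the $L^1$ bound gives $\mu\ge-C$. Thus $\tilde u_t\ge\psi-C$ for all $t$.

**Step 3: second derivatives.** Suppose $\log\lambda_1-A(\tilde u-\psi)$ attains its maximum over $X\times[t_0,t_1]$ at a time $t>t_0$. Define $\ell$ as in Section 5.

From (8.1) we have $\lambda_iF_i=\sum_{J\ni i}b_J\lambda^{-J}\ge\lambda_1F_1$. This gives $(F_i-F_1)/(\lambda_1-\lambda_i)\ge F_i/\lambda_1$. Also, for $y\in\mathbb C^n$,
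$$-\sum F_{ij}y_i\bar y_j=\sum_Jb_J\lambda^{-J}\Big(\Big|\sum_{i\in J}\frac{y_i}{\lambda_i}\Big|^2+\sum_{i\in J}\frac{|y_i|^2}{\lambda_i^2}\Big)\ge\frac{F_1|y_1|^2}{\lambda_1}.$$
Since $\chi_t$ is closed, $S_{i1}=\partial_i\ell$. Formula (5.1) therefore yields
$$(\partial_t-L)\log\ell\le C\mathcal F.$$

By Lemma 3.1(b), statement (9.2) applies to
$$B=\chi_t-A^{-1}dd^c\log\ell-\tfrac\delta2\omega+R\,i\,dz_1\wedge d\bar z_1.$$
Concavity of $F$ gives $A^{-1}L\log\ell\le\dot u-\eta-\frac\delta2\mathcal F+RF_1$. At the maximum point, $\partial_t\log\ell\ge A(\dot u-a')$. Hence
$$C\mathcal F\ge A\big(\tfrac34\eta-RF_1+\tfrac\delta2\mathcal F\big).$$
Choose $A\ge2C/\delta$. Since $F_1\le C_2/\lambda_1$, this bounds $\lambda_1$ at the maximum point. With Step 2, we obtain $\chi_t\le Ce^{-A\psi}\omega$ for all $t$.

**Step 4: smooth convergence.** On compact subsets of $X\setminus Z$, the function $\tilde u$ is bounded. Step 3 and the bound $Q\le C_2$ make the equation uniformly parabolic there. The Krylov–Safonov estimate gives Hölder bounds for $\dot u$, and [TWWY] then gives spatial $C^{2,\gamma}$ bounds for $\tilde u_t$.

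Interpolation with the bound on $\partial_t\tilde u$ shows that $\chi_t$ is also Hölder in time. Parabolic Schauder estimates give bounds of all orders. By Step 1, $\chi_t\to T$ in $C^\infty_{loc}(X\setminus Z)$. ∎
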